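\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

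\begin{document}

\title{Finite Mapping Class Group Orbits and Finite-Gap Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite mapping class group orbits on the $SL_n$-character variety of the
once-punctured torus with boundary monodromy $\diag(t,\dots,t,t^{1-n})$. The classification
holds in every rank $n$ and for every $t$ outside a finite set of roots of unity.
Up to isogeny and translation, the orbits correspond to the Darboux--Treibich--Verdier
potentials and to two further series of finite-gap potentials with poles at points of order
three. As a consequence, we find all algebraic solutions of the isomonodromic elliptic
Calogero--Moser system with irrational coupling, for any number of particles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Isomonodromic deformations and mapping class groups}
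At the beginning of the twentieth century, Fuchs, Schlesinger and Garnier found the nonlinear
equations that govern monodromy-preserving deformations of linear differential equations. The
simplest of them is Painlev\'e VI. Its general solution is highly transcendental, and the
search for the exceptional algebraic solutions is as old as the subject. This search has a
topological form. The monodromy of a linear equation on a punctured surface is a point of a
character variety, and analytic continuation of an isomonodromic deformation moves that point
by the mapping class group. Algebraic solutions thus correspond to finite orbits; see
\cite{CH} for a precise statement.

In rank two, the finite orbits were determined over the last three decades. Dubrovin and
Mazzocco \cite{DM} treated a one-parameter family of Painlev\'e VI equations, which amounts to
the once-punctured torus. Lisovyy and Tykhyy \cite{LT} treated the four-punctured sphere, and
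Biswas, Gupta, Mj and Whang \cite{BGMW} all surfaces of positive genus. For spheres with more
punctures, Lam, Landesman and Litt \cite{LLL} settled the case of a local monodromy of infinite
order, and Bronstein and Maret \cite{BM} completed the list.

In higher rank the problem is largely open; it is surveyed in \cite{Li}. Landesman and Litt
\cite{LL} proved that a representation with finite orbit has finite image if its rank is less
than $\sqrt{g+1}$, where $g$ is the genus. This says nothing about the torus beyond rank one.
In rank three, Bronstein, Le Fils and Maret \cite{BLM} recently classified the fixed points
for $PU(2,1)$. On the once-punctured torus the irreducible ones come from the Burau
representation, in agreement with Formanek's results \cite{Fo}. Their boundary monodromy is
a scalar multiple of a pseudo-reflection. In this paper we consider such boundary monodromy
in arbitrary rank, and orbits of arbitrary finite size.

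\subsection{Many-body systems and finite-gap potentials}
The smallest noncentral conjugacy classes in $SL_n$ lead to pairs of matrices with
\begin{equation}\label{eq:rank}
\rk(XY-tYX)\le 1 .
\end{equation}
Such pairs, up to conjugation, form the phase space of the trigonometric
Ruijsenaars--Schneider system, and the mapping class group $SL_2(\Z)$ is its group of
dualities \cite{FGNR,Ob}. Levin and Olshanetsky \cite{LO} showed that the corresponding
isomonodromy equation is the elliptic Calogero--Moser system, with the modulus as time:
\begin{equation}\label{eq:CM}
(2\pi i)^2\frac{d^2q_j}{d\tau^2}=\nu^2\sum_{k\ne j}\wp'(q_j-q_k;\tau),
\qquad j=1,\dots,n,\qquad t=e^{2\pi i\nu}.
\end{equation}
For $n=2$ this is Painlev\'e VI, and \eqref{eq:rank} gives the cubic surfaces of \cite{DM}.

The equilibria of the autonomous system have a separate history. Airault, McKean and Moser
\cite{AMM} identified them with the poles of elliptic finite-gap potentials. Particles may
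collide in clusters of triangular size, and the best-known examples are the
Darboux--Treibich--Verdier potentials
\[
u(z)=\sum_{i=0}^3m_i(m_i+1)\wp(z-\omega_i),
\]
where the $\omega_i$ are the $2$-torsion points (see \cite{Ve}). These are equilibria for all
$\tau$ at once. We will see that equilibria with this property account for all finite orbits,
except at finitely many values of $t$.

\subsection{The List of Finite Orbits}
Table \ref{tab} shows three families of configurations of torsion points on an elliptic curve.
A point of multiplicity $m$ stands for a cluster of $m(m+1)/2$ particles.

\begin{table}[ht]
\begin{tabular}{c|c|c|c}
Type & Multiplicities at $\omega_0=0,\omega_1,\omega_2,\omega_3$
 & Further points, of multiplicity $1$ & Particles\\ \hline
I & $(m_0,m_1,m_2,m_3)$ & none & $\sum m_i(m_i+1)/2$\\
II & $(3l+1,l,l,l)$ & one pair $\pm p$ of order $3$ & $6l(l+1)+3$\\
II & $(3l+1,l,l,l)$ & all eight points of order $3$ & $6l(l+1)+9$
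\end{tabular}
\medskip
\caption{The basic configurations. Here $m_i\ge0$ and $l\ge1$.}\label{tab}
\end{table}

Pull these configurations back by isogenies, translate them, and keep those which have $n$
particles with sum zero. This gives a finite set $\cS_n$. Our main result, Theorem
\ref{Th:main}, is the following.
\emph{For every $t\in\C^\times$ outside a finite set $\cE_n$ of roots of unity, the
$SL_n$-characters that satisfy \eqref{eq:rank} and have finite orbit are in
$SL_2(\Z)$-equivariant bijection with $\cS_n$.}

Each of these characters is the monodromy of an explicit differential equation. The
configurations without clusters give all algebraic solutions of \eqref{eq:CM} for
$\nu\notin\Q$ (Corollary \ref{Cor:alg}). When $t$ is not a root of unity, there are no finite
orbits with this boundary monodromy in genus $g\ge2$ (Remark \ref{Rem:genus}). For such $t$
the list therefore covers every once-punctured surface of positive genus.

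\subsection{Exceptional Couplings}
Some values of $t$ must be excluded. For $n=2$ they carry the Picard solutions and the five
polyhedral solutions of \cite{DM}. We prove that $\cE_n$ is finite, but we do not compute it,
and we do not classify the additional orbits over it.

\subsection{Structure of the Paper}
Section \ref{Sec:RS} contains the linear algebra of the relation \eqref{eq:rank}. In Section
\ref{Sec:Exist} we construct a finite orbit from each configuration in $\cS_n$. In Section
\ref{Sec:Limit} we go the other way. A family of finite orbits degenerates at $t=1$ to a
configuration of torsion points, and each Dehn twist forces certain trigonometric
Schr\"odinger operators to have trivial monodromy. Section \ref{Sec:Class} solves these
conditions. In Section \ref{Sec:Main} we show that, for $t\notin\cE_n$, every finite orbit
belongs to such a family, and we deduce the main theorem.

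\section{The Ruijsenaars--Schneider Space and Dehn Twists}\label{Sec:RS}

Fix $n\ge2$ and write $\ee(x)=e^{2\pi ix}$. Let $\cO=\C[[s]]$ and $\K=\C((s))$. We replace
$\K$ by a finite extension whenever this is convenient.

\begin{Def}
The \emph{Ruijsenaars--Schneider space}
$\cX\subset\C^\times\times (SL_n^2/\!/SL_n)$ consists of the points $(t,\xi)$ such that $\xi$
is the character of a pair $X,Y\in SL_n$ satisfying \eqref{eq:rank}. Its fibre over $t$ is
denoted by $\cX_t$.
\end{Def}

This is a closed subvariety defined over $\Q$. The Dehn twists
\begin{equation}\label{eq:twists}
(X,Y)\mapsto(X,YX),\qquad (X,Y)\mapsto(XY,Y)
\end{equation}
preserve $XYX^{-1}Y^{-1}$ and generate the action of $SL_2(\Z)$ on each $\cX_t$.

\subsection{The rank one condition}
For $t=1$ the following lemma is classical; see \cite{Gu}.

\begin{Lem}\label{Lem:dich}
Let $AB-tBA=uv$ over an algebraically closed field, where $t\neq 0$, $u$ is a column and $v$
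is a row.
\begin{enumerate}
\item Either $v$ vanishes on $\ker B$ and $\ker B$ is $A$-invariant, or $u\in\im B$ and
$\im B$ is $A$-invariant.
\item If $B$ is nilpotent, or if $t=1$, then the pair $(A,B)$ is triangularizable.
\item If $A,B$ are invertible and $t$ is not a root of unity, then the pair is irreducible.
\end{enumerate}
\end{Lem}

\begin{proof}
If $Bw=0$, then $-tBAw=(vw)u$. This gives (1). Part (2) follows by induction on the size;
when $t=1$ we first subtract an eigenvalue from $B$. In (3), given a proper nonzero invariant
subspace, $AB-tBA$ vanishes on it or on the quotient. Taking determinants there shows that
$t$ is a root of unity.
\end{proof}

\begin{Lem}\label{Lem:lattice}
Let $(A,B)$ be an absolutely irreducible pair over $\K$ whose eigenvalues lie in $\cO$.
Suppose that $\rk(AB-tBA-\varepsilon B)\le1$, with $t\in\cO^\times$ and $\varepsilon\in\cO$.
Then $A$ and $B$ preserve an $\cO$-lattice.
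\end{Lem}

\begin{proof}
The traces of all words in two matrices are polynomials in finitely many of them. If these
generators are integral, then there is an invariant lattice. Indeed, by Burnside's theorem
some words form a basis of the matrix algebra, and $\cO\langle A,B\rangle$ lies in the
$\cO$-span of the dual basis.

Otherwise, choose $c\in s\cO$ so that for the pair $(cA,cB)$ all the generators are integral
and one is a unit. This pair preserves a lattice. Its reduction consists of two nilpotent
matrices with $\rk(\bar A\bar B-\bar t\bar B\bar A)\le1$. By Lemma \ref{Lem:dich}(2), every
nonempty word in them has trace zero, which is a contradiction.
\end{proof}

Apply the lemma to the irreducible constituents of a $\K$-point of $\cX$. The valuative
criterion of properness gives the following.

\begin{Cor}\label{Cor:finite}
The morphism that sends a point of $\cX$ to $t\in\C^\times$ and the characteristic polynomials
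of $X$ and $Y$ is finite.
\end{Cor}

\subsection{Eigenvalues on a finite orbit}

\begin{Prop}\label{Prop:dehn}
Suppose that a point of $\cX$, over $\C$ or over $\K$, has finite orbit. Then every eigenvalue
$x$ of $X$, $Y$ or $XY$ satisfies $x^j=t^k$ for some integers $j>0$ and $k$.
\end{Prop}

\begin{proof}
Using the action of $SL_2(\Z)$, it is enough to treat $X$. Take a semisimple representative
and write $XY-tYX=uv$. Decompose the space as $V_1\oplus V_2$, where $V_1$ is the sum of the
generalized eigenspaces of $X$ with eigenvalues in $xt^{\Z}$, and $V_2$ is the sum of the
others. In block form,
\begin{equation}\label{eq:blocks}
X_iY_{ij}-tY_{ij}X_j=u_iv_j .
\end{equation}
For $i\ne j$, the matrices $X_i$ and $tX_j$ have disjoint spectra.

We claim that $Y_{11}$ is invertible. If not, apply Lemma \ref{Lem:dich}(1) to $(X_1,Y_{11})$.
In the first case, $Y_{21}$ intertwines $tX_1$ on $\ker Y_{11}$ with $X_2$. It therefore
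vanishes on $\ker Y_{11}$, and $Y$ is singular. In the second case, the left kernel of $Y_{11}$
is $X_1$-invariant and annihilates $u_1$. By the same argument it annihilates $Y_{12}$, and
again $Y$ is singular. This proves the claim.

For some $N>0$, the pairs $(X,YX^N)$ and $(X,Y)$ are conjugate. The conjugating matrix
commutes with $X$, so it is block diagonal. Hence $Y_{11}X_1^N$ is conjugate to $Y_{11}$, and
$\det X_1^N=1$.
\end{proof}

\section{Finite Orbits from Finite-Gap Potentials}\label{Sec:Exist}

\subsection{Configurations}
Let $\T=(\Q/\Z)^2$, and let $\T[N]$ be its $N$-torsion subgroup. We identify
$p=(a_p,b_p)\in\T$ with the rank one character $(\ee(a_p),\ee(b_p))$, so that $SL_2(\Z)$ acts
on $\T$. We also identify $p$ with the point $q_p=b_p-a_p\tau$ of the curve
$E_\tau=\C/(\Z+\tau\Z)$.

\begin{Def}
A \emph{configuration} is a finitely supported function $m\colon\T\to\Z_{\ge0}$. We put
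$n_p=m(p)(m(p)+1)/2$. The \emph{degree} of $m$ is $\sum n_p$, and $m$ is \emph{centred} if
$\sum n_pp=0$.
\end{Def}

\begin{Def}
A configuration is \emph{basic} if it is of one of the following types.
\begin{enumerate}
\item[(I)] It is supported on $\T[2]$.
\item[(II)] It equals $3l+1$ at $0$, $l$ on $\T[2]\setminus0$, $1$ on $C\setminus0$, and $0$
elsewhere. Here $l\ge1$ and $C$ is a nonzero subgroup of $\T[3]$.
\end{enumerate}
A configuration is \emph{standard} if it has the form $p\mapsto m_0(\varphi p+c)$, where $m_0$
is basic, $\varphi$ is a nonsingular integer matrix and $c\in\T$. The set of centred standard
configurations of degree $n$ is denoted by $\cS_n$.
\end{Def}

The set $\cS_n$ is finite. Indeed, the degree bounds $m_0$ and $|\det\varphi|$, the matrix
$\varphi$ matters only up to the left action of $GL_2(\Z)$, and a configuration has finitely
many centred translates.

The equations in the next lemma are the conditions of Duistermaat and Gr\"unbaum \cite{DG} for
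the potential $2\sum n_p\wp(z-q_p)$ to have trivial monodromy.

\begin{Lem}\label{Lem:locus}
If $m$ is standard, then for all $\tau$ and all $p$ in the support of $m$,
\begin{equation}\label{eq:locus}
\sum_{p'\ne p}n_{p'}\,\wp^{(k)}(q_p-q_{p'})=0,\qquad k=1,3,\dots,2m(p)-1.
\end{equation}
\end{Lem}

\begin{proof}
The sum of the translates of $\wp$ by a finite subgroup is, up to an additive constant, the
Weierstrass function of the quotient curve. So we may assume that $m$ is basic. Then $m$ is
symmetric about each point of $\T[2]$, which gives \eqref{eq:locus} at those points. In type
II, put $n'=l(l+1)/2$. Since $n_0=9n'+1$, we have
\[
\sum n_p[p]=\sum_{p\in C}[p]+n'\sum_{p\in\T[2]}[p]+8n'[0].
\]
At a point $p\in C\setminus0$, the first sum contributes zero by symmetry. The other two
contribute $8n'\wp'(2q_p)+8n'\wp'(q_p)$, which vanishes because $2p=-p$.
\end{proof}

For $|C|=3$, these potentials belong to the class studied in \cite{Sm}, and the last identity
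is the one behind a known family of algebraic solutions of Painlev\'e VI (see \cite{LT}).

\subsection{The Lax connection}
For $\nu\ne0$, let $\cC_n(\nu)$ be the space of conjugacy classes of pairs of $n\times n$
matrices with $\rk([Q,P]-\nu)=1$. By \cite{Wi}, it is a smooth irreducible symplectic variety.
A dense open subset is given by
\begin{equation}\label{eq:generic}
Q=\diag(q_j),\qquad P_{jj}=\eta_j,\qquad P_{jk}=-\frac{\nu}{q_j-q_k},
\end{equation}
and $(q_j,\eta_j)$ are Darboux coordinates on it.

Let $\Phi(w,z)=\theta'(0)\theta(z+w)/(\theta(z)\theta(w))$, where $\theta$ is the odd Jacobi
theta function. The function $f(w,z)=w\Phi(w,z)$ is regular at $w=0$, and $f(0,z)=1$. Suppose
that no two eigenvalues of $Q$ differ by a nonzero lattice point. As in \cite{CEE}, consider
the equation
\begin{equation}\label{eq:lax}
\partial_z\Psi+L(z)\Psi=0,\qquad L(z)=f(\operatorname{ad}Q,z)P .
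\end{equation}
We have $L(z+1)=L(z)$ and $L(z+\tau)=\ee(-Q)L(z)\ee(Q)$, and $L$ has a simple pole at $0$ with
residue $[Q,P]$. Continuation along two sides of a period parallelogram defines the monodromy:
\[
\Psi(z+1)=\Psi(z)X,\qquad \Psi(z+\tau)=\ee(-Q)\Psi(z)Y .
\]
If $n\nu\notin\Z$, then $XYX^{-1}Y^{-1}$ is conjugate to $\ee([Q,P])$. Hence \eqref{eq:rank}
holds with $t=\ee(\nu)$, and by continuity it holds for all $\nu$.

On the locus \eqref{eq:generic}, $L$ is Krichever's Lax matrix \cite{Kr}. We use three
properties of its monodromy character.
\begin{enumerate}
\item[(a)] It is constant along the solutions of \eqref{eq:CM}, with
$\eta_j=2\pi i\,dq_j/d\tau$ \cite{LO,Ta}. This is the flow, in the time $\tau/2\pi i$, of
\[
h=\frac12\sum_j\eta_j^2-\nu^2\sum_{j<k}\wp(q_j-q_k).
\]
\item[(b)] It is unchanged by $(q_j,\eta_j)\mapsto(q_j+k_j-l_j\tau,\ \eta_j-2\pi il_j)$, for
integers $k_j,l_j$. This substitution is the gauge transformation $\diag(\ee(l_jz))$.
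\item[(c)] Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ and
$J=c\tau+d$. The substitution
\[
(\tau,z,Q,P)\mapsto\big((a\tau+b)/J,\ z/J,\ Q/J,\ JP-2\pi icQ\big)
\]
changes the character by the corresponding mapping class. By the modular law of $\theta$, it
acts on \eqref{eq:lax} as the gauge transformation $\ee(czQ/J)$.
\end{enumerate}

\subsection{Clusters of particles}
The fixed points of the action $(Q,P)\mapsto(cQ,c^{-1}P)$ of $\C^\times$ on $\cC_n(1)$ are
labelled by the partitions of $n$. The tangent weights at a fixed point are the hook lengths
and their negatives \cite{Wi,FG}; compare \cite[Ch.~5]{Na}. Let $(N_m,Z_m)$ be the fixed point
of the staircase $(m,m-1,\dots,1)$. Its hook lengths are $1,3,\dots,2m-1$, so
\begin{equation}\label{eq:weights}
d\tr Q^k=d\tr P^k=0\ \text{ at }(N_m,Z_m),\qquad\text{unless }k\in\{1,3,\dots,2m-1\}.
\end{equation}
Both $N_m$ and $Z_m$ are nilpotent. The point is also fixed by $P\mapsto P+cQ$, since this is
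the flow of a multiple of $\tr Q^2$ (see also \cite{BG}).

Given $m\in\cS_n$, lift the points of its support to $\Q^2$ and put
\begin{equation}\label{eq:cluster}
Q_p=q_p+N_{m(p)},\qquad P_p=-2\pi ia_p+\nu Z_{m(p)} .
\end{equation}
Write $[Q_p,P_p]=\nu(1-u_pv_p)$. We glue these blocks to a pair $(Q,P)$. The matrix $Q$ is
$\bigoplus Q_p$, the diagonal blocks of $P$ are the $P_p$, and its other blocks are the unique
solutions of
\begin{equation}\label{eq:glue}
Q_pP_{pp'}-P_{pp'}Q_{p'}=-\nu u_pv_{p'} .
\end{equation}

\begin{Def}
We denote by $\rho_m(\nu)$ the monodromy character of \eqref{eq:lax} for this pair.
\end{Def}

\begin{Thm}\label{Th:exist}
The character $\rho_m(\nu)$ lies in $\cX_{\ee(\nu)}$, is entire in $\nu$, and does not depend
on $\tau$ or on the lifts. Moreover, $\rho_m(0)=\bigoplus_p p^{\oplus n_p}$, and
$\gamma\rho_m(\nu)=\rho_{\gamma m}(\nu)$ for all $\gamma\in SL_2(\Z)$. In particular,
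$\rho_m(\nu)$ has finite orbit.
\end{Thm}

\begin{proof}
The matrix $L$ is affine in $\nu$, so the monodromy is entire. At $\nu=0$ it is
$X=\bigoplus\ee(a_p)$, $Y=\bigoplus\ee(b_p+N_{m(p)})$. Since $\tr L=\tr P$ does not depend on
$\nu$ and $m$ is centred, we have $X,Y\in SL_n$ for all $\nu$.

Now let $\nu\ne0$. The gluing \eqref{eq:glue} is defined in a neighbourhood of the point
\eqref{eq:cluster} in $\prod_p\cC_{n_p}(\nu)$. On a dense subset it is the identity in the
coordinates $(q_j,\eta_j)$. The monodromy character is holomorphic in this neighbourhood, and
so is
\[
h=\frac12\sum_p\tr P_p^2
-\nu^2{\sum}'\Big(\wp(q_j-q_k)-\frac1{(q_j-q_k)^2}\Big)-\nu^2{\sum}''\wp(q_j-q_k).
\]
Here $\sum'$ runs over pairs of eigenvalues in the same block, and $\sum''$ over the other
pairs. By continuity, (a), (b) and (c) hold in the whole neighbourhood.

We compute $dh$ at the point \eqref{eq:cluster}. The last two sums are power series in the
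functions $\tr(Q_p-q_p)^k$, $k\ge1$, which vanish at this point. The linear part of $\sum'$
involves only even $k$. In $\sum''$, the coefficient of $\tr(Q_p-q_p)^k$ is the left side of
\eqref{eq:locus} divided by $k!$. By \eqref{eq:weights} and Lemma \ref{Lem:locus}, both sums
have zero differential. Applying \eqref{eq:weights} to the first sum as well, we get
\[
dh=-2\pi i\sum_pa_p\,d\tr P_p .
\]
The equations of motion at this point are therefore $dQ_p/d\tau=-a_p$ and $dP_p/d\tau=0$.
So \eqref{eq:cluster} is a trajectory, and its monodromy is constant by (a).

Independence of the lifts follows from (b). The substitution (c) fixes the staircase points
and changes the $(a_p,b_p)$ by an element of $SL_2(\Z)$. Hence
$\gamma\rho_m(\nu)=\rho_{m'}(\nu)$ for some $m'\in\cS_n$ independent of $\nu$. Setting $\nu=0$
gives $m'=\gamma m$.
\end{proof}

\section{The Limit $t\to1$ and Monodromy-Free Operators}\label{Sec:Limit}

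\begin{Def}
A \emph{formal family} is a pair $X,Y\in SL_n(\K)$ satisfying \eqref{eq:rank} with
$t\in1+s\cO$, $t\ne1$. It is \emph{integral} if the eigenvalues of $X$ and $Y$ lie in $\cO$.
\end{Def}

A formal family is absolutely irreducible by Lemma \ref{Lem:dich}(3). If it has finite orbit,
then it is integral by Proposition \ref{Prop:dehn}.

\subsection{The Hilbert scheme}
Let $\cH$ be the quotient by the free action of $GL_n$ of the space of tuples
\[
(t,X,Y,u,v),\qquad X,Y\in GL_n,\qquad XYX^{-1}Y^{-1}=t+uv,
\]
in which $u$ is a cyclic vector for the pair $(X,Y)$. The twists \eqref{eq:twists} act on
$\cH$, leaving $u$ and $v$ unchanged. At $t=1$ we have $v=0$, and the fibre $\cH_1$ is the
Hilbert scheme of $n$ points on $(\C^\times)^2$ \cite[Ch.~2]{Na}. The map $t\colon\cH\to\C^\times$
is smooth along $\cH_1$. Indeed, an element of the cokernel of the linearized equation gives a
matrix that commutes with $X,Y$ and kills $u$, and such a matrix is zero.

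An integral formal family defines a unique $\K$-point of $\cH$, and this extends to an
$\cO$-point. To see this, use the lattice $\cO\langle X,Y\rangle u$, which exists by Lemma
\ref{Lem:lattice}. The vector $u$ is primitive in it, so $v$ is integral.

\begin{Prop}\label{Prop:unique}
Consider a formal family with finite orbit. Its limit in $\cH_1$ is the ideal
$\prod_{p\in\T}\mathfrak m_p^{m(p)}$, where $m$ is a centred configuration of degree $n$. Two
such families with the same $t$ and the same $m$ are conjugate.
\end{Prop}

\begin{proof}
The limit ideal $I$ is fixed by a subgroup $\Gamma$ of finite index. Its support therefore
consists of torsion points, and we may assume that $\Gamma$ fixes each of them. In logarithmic
coordinates at such a point, $\Gamma$ acts linearly, as a Zariski dense subgroup of $SL_2$.
The spaces $\Sym^k\C^2$ are irreducible and pairwise nonisomorphic, so the local ideal is a
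power of the maximal ideal. The colength of $\mathfrak m_p^{m(p)}$ is $n_p$, and $m$ is centred
because $\det X=\det Y=1$.

Now take two distinct $\cO$-points of $\cH$ with the same $t$ and the same limit $I$, both
fixed by a subgroup of finite index. At the first order in $s$ at which they differ, their
difference is a nonzero invariant vector in
\[
T_I\cH_1=\bigoplus_p\Hom\big(\Sym^{m(p)}\C^2,\Sym^{m(p)-1}\C^2\big).
\]
This space has no such vectors.
\end{proof}

We call $m$ the \emph{limit configuration} of the family. It is determined by the reduction
of the character modulo $s$.

\subsection{The trigonometric Calogero--Moser limit}

\begin{Def}
A finitely supported function $m\colon\Q/\Z\to\Z_{\ge0}$ is \emph{monodromy-free} if all
eigenfunctions of
\[
\mathcal L_m=-\partial_x^2+\sum_a\frac{m(a)(m(a)+1)}{\sin^2(x-\pi a)},
\]
for all eigenvalues, are meromorphic on $\C$.
\end{Def}

The monodromy around a pole is an entire function of the eigenvalue. It is therefore enough
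to check this condition for all but finitely many eigenvalues.

\begin{Def}
A \emph{line} in $\T$ is a level set of a primitive integer linear form. It is identified with
$\Q/\Z$, uniquely up to sign and translation. A configuration is \emph{admissible} if its
restriction to every line is monodromy-free.
\end{Def}

Any two points of $\T$ lie on a line. The determinant in the next lemma is a KP tau function
of the kind considered in \cite{KG}.

\begin{Lem}\label{Lem:KP}
Let $H,Y$ be complex matrices with $\rk([H,Y]-Y)\le1$. Suppose that the conjugation-invariant
polynomials of the pair $(H,Ye^{yH})$ do not depend on $y$. Then all eigenfunctions of
$\partial_x^2+2\big(\log\det(1-e^xY)\big)''$ are meromorphic.
\end{Lem}

\begin{proof}
Put $A=H-\frac12$ and $B=H+\frac12$, so that $AY-YB=uv$. Define
\[
U=e^{-Ax-A^2y}u,\qquad V=ve^{Bx+B^2y},\qquad G=1-e^{-Ax-A^2y}Ye^{Bx+B^2y}.
\]
For $k$ outside the spectrum of $A$, put $E=e^{kx+k^2y}$ and $\Omega=(k-A)^{-1}UE$. With
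$D=\partial_y-\partial_x^2$, we have
\[
DV=0,\quad DE=0,\quad G_x=UV,\quad DG=-2U_xV,\quad \Omega_x=UE,\quad D\Omega=-2U_xE .
\]
Let $\chi=VG^{-1}$ and $w=\chi U=(\log\det G)_x$. Applying $D$ to $\chi G=V$ gives
$D\chi=2w_x\chi$. It follows that $\psi=E-\chi\Omega$ satisfies $D\psi=2w_x\psi$. The formula
for the determinant of a rank one perturbation gives
\[
\psi=E\,\frac{\det\big(1-e^xYe^{2yH}(k-B)(k-A)^{-1}\big)}{\det\big(1-e^xYe^{2yH}\big)},
\]
and the denominator is $\det G$. By hypothesis, neither determinant depends on $y$. Hence
$\psi_{xx}+2w_x\psi=k^2\psi$. For all but finitely many $k$, the values $\pm k$ give two
independent meromorphic solutions.
\end{proof}

We now use the scaling limit that takes the Ruijsenaars--Schneider relation to the
trigonometric Calogero--Moser relation, as in \cite[\S4.2]{KZ}. We apply it to one spectral
block of $X$. In this limit a power of the Dehn twist becomes the Calogero--Moser flow.

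\begin{Thm}\label{Th:adm}
The limit configuration of a formal family with finite orbit is admissible.
\end{Thm}

\begin{proof}
Using the action of $SL_2(\Z)$, we may assume that the line is $\{a_p=c\}$. Put
$\zeta=\ee(c)$. Let $V_1$ be the sum of the generalized eigenspaces of $X$ whose eigenvalues
are congruent to $\zeta$ modulo $s$, and use the block notation \eqref{eq:blocks}. The
projector onto $V_1$ lies in $\cO[X]$ by Hensel's lemma. Hence the characteristic polynomial
of $Y_{11}$ is integral, and its reduction is
\begin{equation}\label{eq:redchar}
\prod_{a_p=c}\big(z-\ee(b_p)\big)^{n_p}.
\end{equation}
In particular, $Y_{11}$ is invertible, and $(X_1,Y_{11})$ is absolutely irreducible.

By Proposition \ref{Prop:dehn}, the eigenvalues of $X_1$ have the form $\zeta t^r$, where
$r\in\Q$ and $t^r$ is the binomial series. So the eigenvalues of
$H=(\zeta^{-1}X_1-1)/(t-1)$ are integral. Equation \eqref{eq:blocks} becomes
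\[
\rk(HY_{11}-tY_{11}H-Y_{11})\le1 .
\]
By Lemma \ref{Lem:lattice}, the pair $(H,Y_{11})$ preserves a lattice. Its reduction
$(\bar H,\bar Y)$ satisfies $\rk([\bar H,\bar Y]-\bar Y)\le1$, and $\bar Y$ has
characteristic polynomial \eqref{eq:redchar}.

Choose $N>0$ such that $\zeta^N=1$ and $(X,YX^N)$ is conjugate to $(X,Y)$. The conjugating
matrix is block diagonal. Thus every invariant polynomial $F$ of a pair of matrices satisfies
\[
F\big(H,\ Y_{11}(1+(t-1)H)^N\big)-F(H,Y_{11})=0 .
\]
Divide by $t-1$ and reduce modulo $s$. We get $(\delta F)(\bar H,\bar Y)=0$, where $\delta$ is
the derivation given by $\delta H=0$, $\delta Y=YH$. Since $\delta$ preserves invariant
polynomials, $\delta^kF$ vanishes at $(\bar H,\bar Y)$ for all $k\ge1$. Hence
$F(\bar H,\bar Ye^{y\bar H})$ does not depend on $y$. Now apply Lemma \ref{Lem:KP} and replace
$x$ by $-2ix$.
\end{proof}

\section{Classification of Admissible Configurations}\label{Sec:Class}

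We call a point \emph{heavy} if $m\ge2$ there, and we put $m^-=\max(m-1,0)$.

\subsection{Darboux transformations}
Monodromy-free functions are real planar locus configurations, as studied in \cite{Mu,FJ}.
Feigin and Johnston \cite{FJ} obtain a class of these from Jacobi-type eigenfunctions by a
Darboux transformation. We first show that, when all poles are real, such a transformation can
always be undone.

Let $m$ be a function on $\Q/\Z$. Put
\[
d=\sum_a m(a),\qquad z_a=\ee(a),\qquad \phi(x)=\prod_a\sin^{m(a)}(x-\pi a).
\]

\begin{Prop}\label{Prop:darboux}
If $m\ne0$ is monodromy-free, then $\mathcal L_{m^-}\phi=d^2\phi$, and $m^-$ is monodromy-free.
\end{Prop}

\begin{proof}
Put $z=e^{2ix}$. For real $k>0$, the equation $\mathcal L_m\psi=k^2\psi$ is Fuchsian in $z$,
with exponents $\pm k/2$ at $0$ and at $\infty$. Let $\psi_k=e^{ikx}(1+O(z))$ be its Frobenius
solution at $z=0$. The function $e^{-ikx}\psi_k$ is meromorphic in $z$, is bounded at infinity,
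and has a pole of order at most $m(a)$ at $z_a$. Hence, up to a constant factor,
\[
\phi\,\psi_k=e^{i(k-d)x}R_k(z),\qquad R_k(0)=1,
\]
where $R_k$ is a polynomial of degree at most $d$ that depends continuously on $k$.

For large $k$, the polynomial $R_k$ has no roots with $|z|\le1$. To see this, fix $a$ with
$j=m(a)>0$ and put $x=\pi a+y/k$. On the ray $y\in i[1,\infty)$ the rescaled potentials are
$O(|y|^{-2})$, uniformly in $k$. The Volterra equation then shows that
$e^{-ik\pi a}\psi_k$ converges there to the solution of
$-\psi''+j(j+1)y^{-2}\psi=\psi$ asymptotic to $e^{iy}$. The differential equation extends the
convergence to all $y\ne0$. The limit is $e^{iy}(-iy)^{-j}\theta_j(-iy)$, where $\theta_j$ is
the reverse Bessel polynomial. All $j$ zeros of $\theta_j$ have negative real part \cite{Gr}.
So $R_k$ has $m(a)$ roots with $|z|>1$ near each $z_a$, and these are all its roots.

Suppose that $\psi_k$ and $\psi_k^*(x)=\overline{\psi_k(\bar x)}$ are linearly independent for
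all $k\ge d$. Two independent solutions have no common zero at a regular point, and one of them
has a pole of order $m(a)$ at $\pi a$. Hence $R_k$ has no roots on $|z|=1$. By continuity,
$R_d$ has no roots with $|z|\le1$, so the argument of $\phi\psi_d=R_d(z)$ is periodic on the
real line. But the derivative of this argument is
$\operatorname{Im}(\psi_d'\bar\psi_d)/|\psi_d|^2$, and the numerator is a nonzero constant.
This is a contradiction.

Therefore $\psi_k$ is proportional to $\psi_k^*$ for some $k\ge d$. Comparing them at
$z=\infty$ gives $\deg R_k=d-k$. Thus $k=d$ and $\mathcal L_m(1/\phi)=d^2/\phi$. It follows that
\[
\mathcal L_m-d^2=(-\partial+\phi'/\phi)(\partial+\phi'/\phi),\qquad
\mathcal L_{m^-}-d^2=(\partial+\phi'/\phi)(-\partial+\phi'/\phi).
\]
The second identity gives $\mathcal L_{m^-}\phi=d^2\phi$. For eigenvalues other than $d^2$,
the operator $\partial+\phi'/\phi$ maps the eigenspaces of $\mathcal L_m$ onto those of
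$\mathcal L_{m^-}$.
\end{proof}

By the partial fraction expansion of $\phi''/\phi$, the equation
$\mathcal L_{m^-}\phi=d^2\phi$ is equivalent to the Stieltjes equations
\begin{equation}\label{eq:stieltjes}
\sum_{b\ne a}m(b)\,\frac{z_a+z_b}{z_a-z_b}=0\qquad\text{whenever }m(a)>0 .
\end{equation}
Put $s_j=\sum m(a)z_a^j$. Multiplying \eqref{eq:stieltjes} by $m(a)z_a^j$ and summing over $a$,
for $j=1,2$, we obtain
\begin{align}
(d-1)s_1&=\sum_a m(a)(m(a)-1)z_a,\label{eq:s1}\\
(d-2)s_2+s_1^2&=2\sum_a m(a)(m(a)-1)z_a^2.\label{eq:s2}
\end{align}

\begin{Cor}\label{Cor:sym}
Let $m\ne0$ be monodromy-free.
\begin{enumerate}
\item If $m^-=0$, then the support of $m$ is a coset of a finite subgroup.
\item If $m^-\ne0$, then every map $a\mapsto ua+c$, with $u\in\widehat\Z^\times$, that preserves
$m^-$ also preserves $m$.
\end{enumerate}
\end{Cor}

\begin{proof}
In (1) we have $\phi''=-d^2\phi$, so the zeros of $\phi$ are equally spaced. In (2), the
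solution of $\mathcal L_{m^-}\phi=d^2\phi$ that is regular at a given heavy point is unique up
to a factor. So a solution $m$ of \eqref{eq:stieltjes} is determined by $m^-$ and $d$. Rotations
and Galois conjugations of the $z_a$ preserve \eqref{eq:stieltjes}.
\end{proof}

\subsection{The arithmetic of a line}
The other lines of $\T$ impose the following condition on the restriction of a configuration
to a given line.
\begin{itemize}
\item[$(*)$] Let $x\in\Q/\Z$ have order $\ell^j\ge4$, with $\ell$ prime. Then the set of $y$ of
order prime to $\ell$ such that $m(x+y)>0$ is empty or is a coset of a finite subgroup.
\end{itemize}

\begin{Lem}\label{Lem:star}
Let $m$ be an admissible configuration whose heavy points lie in $\T[6]$. Then $(*)$ holds on
every line through $0$.
\end{Lem}

\begin{proof}
Let the line be $\ker\lambda$. Let $N$ be the part prime to $\ell$ of an integer that kills the
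support of $m$. By the Chinese remainder theorem, and since unimodular vectors modulo an
integer have primitive lifts, there is a primitive form $\lambda'\equiv\lambda\pmod N$ such
that $\lambda'(x)$ has order $\ell^j$. The line $\{\lambda'=\lambda'(x)\}$ avoids $\T[6]$. By
Corollary \ref{Cor:sym}(1), the support of $m$ on it is empty or a coset. Intersect this set
with the coset $x+(\ker\lambda\cap\T[N])$, which lies on the same line.
\end{proof}

In the next three lemmas, $m$ is a monodromy-free function on $\Q/\Z$ that is invariant under
$\widehat\Z^\times$, satisfies $(*)$, and has heavy points only of orders $1$, $2$ and $3$.
Consider the points of order at least $3$ at which $m=1$. Let $2r$ be their number and $S$ the
set of their orders. Let $-\sigma$ and $-\beta$ be the sums of $z_a$ and of $z_a^2$ over these
points.

\begin{Lem}\label{Lem:arith}
There are integers $\alpha_0,\alpha_1\ge0$ and $\epsilon\in\{0,1\}$ such that
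\[
\sigma=\alpha_0-\alpha_1,\qquad \beta=\alpha_0+\alpha_1+2\epsilon .
\]
The set $S$ contains at least $\alpha_0$ odd primes and at least $\alpha_1$ doubles of odd
primes, and it contains $4$ if $\epsilon=1$. Moreover, $m(0)\equiv1$ modulo every odd prime
in $S$.
\end{Lem}

\begin{proof}
Let $S_i$ be the set of odd $e$ with $2^ie\in S$, and let $M_i=\sum_{e\in S_i}\mu(e)$, where
$\mu$ is the M\"obius function. The values of the Ramanujan sums give
\[
-\sigma=M_0-M_1,\qquad -\beta=M_0+M_1-2M_2 .
\]
A coset in $\Q/\Z$ is the sum of its $2$-primary part and its odd part. If the coset is stable
under $-1$, then its odd part is a subgroup. So by $(*)$, the set $S_2$ is empty or consists of
all divisors of some integer. We put $\epsilon=M_2\in\{0,1\}$.

Let $i\in\{0,1\}$, and let $\ell\ge5$ be a prime that divides a squarefree element of $S_i$.
By the same reasoning, the squarefree elements of $S_i$ divisible by $\ell$ are the multiples
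of $\ell$ that divide some squarefree $E_\ell$. If a prime $\ell'\ge5$ divides $E_\ell$, then
$E_\ell$ and $E_{\ell'}$ divide each other. Hence the squarefree elements of $S_i$ other than
$3$ split into disjoint classes $\{e:\ e\mid E,\ e\nmid3\}$. Each class contains a prime and
contributes $0$ or $-1$ to $M_i$. The element $3$, if present, contributes $-1$. We put
$\alpha_i=-M_i$.

Finally, let $\ell\in S$ be an odd prime, and take \eqref{eq:stieltjes} at a point $a$ of order
$\ell$. The terms with $\ell b=0$ add up to $(m(0)-1)(z_a+1)/(z_a-1)$. For all other $b$, the
$\ell$-adic valuation of $z_a-z_b$ is smaller than that of $z_a-1$. Hence $\ell\mid m(0)-1$.
\end{proof}

\begin{Lem}\label{Lem:A}
Put $g=m(0)$ and $h=m(\frac12)$. Suppose that $g\ge2$, that $g>h$, and that the points of
order $3$ are not heavy. Then either $S=\varnothing$, or $S=\{3\}$ and $g=3h+1$.
\end{Lem}

\begin{proof}
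Assume that $r\ge1$, and put $w=g+h$ and $\kappa=\sigma^2/r$. We have $d=w+2r$,
$s_1=g-h-\sigma$ and $s_2=w-\beta$. The right side of \eqref{eq:s1} is $(g-h)(w-1)>0$, so
$s_1\ge1$. Equations \eqref{eq:s1} and \eqref{eq:s2} become
\begin{equation}\label{eq:A}
2rs_1=\sigma(w-1),\qquad w(2r-\beta-\kappa)=(r-1)(2\beta+\kappa).
\end{equation}
In particular, $\sigma\ge1$ and $\alpha_0>\alpha_1$. If $r=1$, this forces $S=\{3\}$, and the
first equation gives $g=3h+1$. Assume from now on that $r\ge2$.

Suppose that $\alpha_0=1$. Then $\sigma=1$, $\beta\in\{1,3\}$ and $w=2rs_1+1$. For $\beta=1$,
the second equation gives $w=1$, which is impossible. For $\beta=3$, it gives
\[
w=\frac{(r-1)(6r+1)}{2r^2-3r-1}.
\]
If $r\ge3$, this is less than $7$, contrary to $w\ge2r+1$. If $r=2$, then $g+h=13$ and
$g-h=4$, which is impossible by parity.

Suppose that $\alpha_0\ge2$. Counting the points supplied by Lemma \ref{Lem:arith} gives
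\[
r\ge\tfrac12\alpha_0(\alpha_0+1)+\alpha_1+\epsilon .
\]
Hence $\kappa<2$. Also $r-\beta\ge1$, except possibly when $\alpha_0=2$ and $\epsilon=1$. In
that case $r\ge\beta$ and $r\ge4$, so $\kappa\le1$. In all cases $2r-\beta-\kappa\ge r-1$, and
\eqref{eq:A} gives
\[
w\le2\beta+\kappa<4\alpha_0+4 .
\]
On the other hand, $g-1>0$ is divisible by $\alpha_0$ distinct odd primes. So
$w>3\cdot5^{\alpha_0-1}\ge4\alpha_0+4$, which is a contradiction.
\end{proof}

\begin{Lem}\label{Lem:B}
The values $m(0)=3l+2$, $m(\frac12)=l+1$, $m(\pm\frac13)=2$ with $l\ge1$ do not occur.
\end{Lem}

\begin{proof}
Here $d=4l+7+2r$ and $s_1=2l-1-\sigma$. Equations \eqref{eq:s1} and \eqref{eq:s2} read
\begin{equation}\label{eq:B}
(d-1)s_1=8l(l+1),\qquad (d-2)s_2=20l(l+1)-s_1^2 .
\end{equation}
The first gives $s_1>0$ and $rs_1=3+\sigma(2l+3)$, so $\sigma\ge0$. Since $3\notin S$, the set
$S$ contains at least $\sigma$ primes $\ell\ge5$, and they all divide $3l+1$. Hence
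$r\ge2\sigma$ and $3l+1\ge5^\sigma$. If $\sigma\ge2$, then
$2\sigma(2l-1-\sigma)\le3+\sigma(2l+3)$ gives $l\le\sigma+3$, which contradicts
$3l+1\ge5^\sigma$. For $\sigma=0$ and $\sigma=1$ there are five solutions:
\[
\begin{array}{c|ccccc}
(\sigma,l,r)&(0,1,3)&(0,2,1)&(1,2,5)&(1,3,3)&(1,5,2)\\ \hline
d-2&15&15&23&23&29\\
20l(l+1)-s_1^2&39&111&116&224&536
\end{array}
\]
In none of them does \eqref{eq:B} give an integer $s_2$.
\end{proof}

\begin{Cor}\label{Cor:line}
Let $m$ be an admissible configuration whose heavy points lie in $\T[2]$. Consider a line
whose $2$-torsion points are $\omega_1$ and $\omega_1+\omega$, with
$g=m(\omega_1)\ge h=m(\omega_1+\omega)$ and $g\ge2$. Let $S$ be the set of orders of
$p-\omega_1$, where $p$ runs over the other points of the support on this line. Then one of the
following holds:
\[
S=\varnothing;\qquad S=\{3\},\ g=3h+1;\qquad S=\{4\},\ g=h;\qquad S=\{3,4,6\},\ g=h=4 .
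\]
If $4\in S$, then the restriction of $m$ to the line has period $\omega$.
\end{Cor}

\begin{proof}
Translate $\omega_1$ to $0$. By Corollary \ref{Cor:sym}(2) and Lemma \ref{Lem:star}, the
restriction is invariant under $\widehat\Z^\times$ and satisfies $(*)$. If $g>h$, apply Lemma
\ref{Lem:A}. If $g=h$, then Corollary \ref{Cor:sym}(2) gives the period $\omega$, so the
restriction has the form $\bar m(2a)$. The function $\bar m$ is monodromy-free, by the identity
\begin{equation}\label{eq:distr}
\sum_{j=0}^{k-1}\sin^{-2}(x+\pi j/k)=k^2\sin^{-2}kx .
\end{equation}
It satisfies $(*)$, because doubling maps cosets onto cosets. Also $\bar m(\frac12)\le1$. Now
apply Lemma \ref{Lem:A} to $\bar m$.
\end{proof}

\subsection{From lines to the torus}
The proof below obtains periods by composing reflections about poles, as in \cite{Ve}.

\begin{Thm}\label{Th:class}
Every nonzero admissible configuration is standard.
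\end{Thm}

\begin{proof}
We use induction on $\max m$. Write $m=m_1\circ\varphi$, where $\ker\varphi$ is the group of
periods of $m$. Every line is the image of a line under $\varphi$, so $m_1$ is admissible by
\eqref{eq:distr}. We may therefore assume that $m$ has no nonzero periods. If $m$ is symmetric
about $p$ and about $p'$, then $2(p-p')$ is a period. So all centres of symmetry lie in one
coset of $\T[2]$.

If $\max m=1$, then each point of the support is a centre of symmetry by Corollary
\ref{Cor:sym}(1). Hence $m$ is a translate of a configuration of type I.

Let $\max m\ge2$. By Proposition \ref{Prop:darboux} and induction, after a translation we have
$m^-=m_0\circ\varphi$ with $m_0$ basic. The function $m^-$ is symmetric about every point of
$\varphi^{-1}(\T[2])$. By Corollary \ref{Cor:sym}(2), $m$ is symmetric about every heavy point
of this set.

Suppose that $m_0$ has type II. Then all points of $\varphi^{-1}(\T[2])$ are heavy, so there are
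only four of them. Thus $\varphi$ is invertible, and $m^-$ has type II. Take a line through $0$
and a heavy point of order $3$. By Corollary \ref{Cor:sym}(2) and Lemma \ref{Lem:star}, Lemma
\ref{Lem:B} applies to this line and gives a contradiction.

So $m_0$ has type I, and every heavy point is a centre of symmetry. After a translation, $m$ is
maximal at $0$ and its heavy points lie in $\T[2]$. Let $\Sigma=-\Sigma$ be the part of the
support outside $\T[2]$. If $\Sigma$ is empty, then $m$ has type I. Otherwise, its points have
order $3$, $4$ or $6$ by Corollary \ref{Cor:line}.

We claim that $\Sigma$ has no point of order $4$. Suppose that $p$ is such a point. We show
that $\omega=2p$ is a period, by considering three kinds of points $y$.
\begin{enumerate}
\item Let $y\in\T[2]$. A line through $y$ and $p$ contains $y+\omega$ and $p+\omega=-p$. If it
has a heavy point, then $m$ has period $\omega$ on it by Corollary \ref{Cor:line}. If not, the
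support on it is a coset containing $\pm p$, and the same conclusion holds.
\item Let $y\in\Sigma$ have order $4$. If $2y=\omega$, then $y+\omega=-y\in\Sigma$. Otherwise, a
line through $y$ and $p$ meets $\T[4]$ in $p+\langle y-p\rangle$, and so avoids $\T[2]$. The
support on it is a coset, and hence contains $y+2(y-p)=-(y+\omega)$. So $y+\omega\in\Sigma$.
\item Let $y\in\Sigma$ have order $3$ or $6$, and put $\omega_1=3y$. This point is heavy, by
Corollary \ref{Cor:line} for a line through $0$ and $y$. The differences $y-\omega_1$ and
$p-\omega_1$ have coprime orders, so some line contains $\omega_1$, $y$ and $p$. On this line
$4\in S$, so $y+\omega\in\Sigma$.
\end{enumerate}
Since $m$ has no nonzero periods, the claim follows.

By Corollary \ref{Cor:line}, all points of $\Sigma$ now have order $3$. Let $p\in\Sigma$. For
each nonzero $\omega\in\T[2]$ there is a line through $0$, $p$ and $\omega$, so
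$m(0)=3m(\omega)+1$. If $\Sigma$ contains a point $p'\ne\pm p$, then a line through $p$ and $p'$
avoids $\T[2]$, and so $-p-p'\in\Sigma$. Thus $\Sigma\cup\{0\}$ is a subgroup of $\T[3]$, and
$m$ has type II.
\end{proof}

\section{Finite Orbits and Algebraic Solutions}\label{Sec:Main}

\subsection{Curves of finite orbits}
Let $\cX^\Gamma$ be the fixed locus of a subgroup $\Gamma\subset SL_2(\Z)$ of finite index. By
Proposition \ref{Prop:dehn} and Corollary \ref{Cor:finite}, its fibres over $t$ are countable,
hence finite. So its components are points and curves, and $t$ is nonconstant on each curve.

\begin{Prop}\label{Prop:curves}
For $m\in\cS_n$, the traces of $\rho_m(\nu)$ are Laurent polynomials in $\ee(\nu/M)$ for some
$M$. The image $\mathcal Z_m$ of $\nu\mapsto(\ee(\nu),\rho_m(\nu))$ is a closed curve, and every
irreducible curve in $\cX^\Gamma$ is one of the $\mathcal Z_m$. For each $\nu$, the fibre of
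$\bigcup_m\mathcal Z_m$ over $\ee(\nu)$ is $\{\rho_m(\nu):m\in\cS_n\}$.
\end{Prop}

\begin{proof}
By Theorem \ref{Th:exist}, the traces of $\rho_m(\nu)$ are entire and are algebraic over
$\C(\ee(\nu))$. Integer shifts of $\nu$ permute their conjugates, so they have a common period
$M$. An algebraic function that is holomorphic on $\C^\times$ is a Laurent polynomial. Since
$t$ is a finite function of $\ee(\nu/M)$, the image is closed.

Let $\mathcal Z\subset\cX^\Gamma$ be an irreducible curve. A place of its function field over
$t=1$ turns its generic point into a formal family with finite orbit. By Theorems \ref{Th:adm}
and \ref{Th:class}, the limit configuration $m$ lies in $\cS_n$. The Taylor series of $\rho_m$
at $0$, evaluated at $\nu=(\log t)/2\pi i$, is another such family with the same $t$ and $m$.
By Proposition \ref{Prop:unique} the two coincide, so $\mathcal Z=\mathcal Z_m$.

The same argument applies to the Taylor series of $\nu\mapsto\rho_m(\nu+k)$ for $k\in\Z$. It
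shows that this function equals $\rho_{m'}(\nu)$ for some $m'\in\cS_n$, which gives the last
statement.
\end{proof}

\subsection{Irrational coupling}
Isolated points are excluded by the Galois argument behind Grothendieck's monodromy theorem,
which Esnault and Kerz \cite{EK} applied to character varieties.

\begin{Thm}\label{Th:irr}
If $\nu\in\C\setminus\Q$, then $m\mapsto\rho_m(\nu)$ is a bijection from $\cS_n$ onto the set
of points of $\cX_{\ee(\nu)}$ with finite orbit.
\end{Thm}

\begin{proof}
Let $t=\ee(\nu)$ and $(t,\xi)\in\cX^\Gamma$. We may take $\Gamma\subset\Gamma(3)$, so that
$\Gamma$ is free. For surjectivity, it is enough by Proposition \ref{Prop:curves} to show that
$(t,\xi)$ is not isolated in $\cX^\Gamma$. Suppose that it is. Then it is defined over
$\overline\Q$.

Let $\Pi$ be the fundamental group of the universal elliptic curve over the modular curve of
$\Gamma$, with its zero section removed. Then $\Pi=F_2\rtimes\Gamma$. The representation $\xi$
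of $F_2$ is irreducible. By choosing intertwiners for free generators of $\Gamma$, we extend it
to $\rho\colon\Pi\to GL_n(\overline\Q)$. At a suitable $\ell$-adic place $\rho$ is integral, so
it extends continuously to the profinite completion $\widehat\Pi$.

Descend the universal curve, together with a base point, to a number field. The Galois group of
this field acts continuously on $\widehat\Pi$ and preserves the closure of $F_2$. An element $g$
sends the loop $c$ around the zero section to a conjugate of $c^{\chi(g)}$, where $\chi$ is the
cyclotomic character \cite[\S2]{EK}. The matrix $\rho(c)=XYX^{-1}Y^{-1}$ acts as $t$ on a
hyperplane. Hence the restriction of $\rho\circ g$ to $F_2$ is a point of $\cX^\Gamma$ over
$t^{\chi(g)}$. Let $g\to1$ along elements for which the $\ell$-adic component of $\chi(g)$ is
not $1$. The resulting points converge $\ell$-adically to $(t,\xi)$. They are different from
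it, because $t$ is not a root of unity. This is a contradiction.

For injectivity, apply Proposition \ref{Prop:dehn} to the Taylor series of $\rho_m$. The
eigenvalues of $X$ have the form $\ee(a_p+r\nu)$ with $r\in\Q$, and each $p$ accounts for $n_p$
of them. By analyticity this holds for all $\nu$. If $\nu\notin\Q$, then $\ee(a+r\nu)$
determines $a\in\Q/\Z$. So $\rho_m(\nu)$ determines the image of the divisor $\sum n_p[p]$ under
$p\mapsto a_p$. By equivariance, it determines the image under every primitive linear form.
These images determine all Fourier coefficients of the divisor, and hence $m$.
\end{proof}

\subsection{Rational coupling}
To treat roots of unity, we expand the eigenvalues to second order at $t=1$. Consider a point
of $\cH_1$ with support $(x_j,y_j)_{j=1}^n$, counted with multiplicity. Call a subset
$J\subset\{1,\dots,n\}$ \emph{separated} if $x_j\ne x_k$, $y_j\ne y_k$ and $x_jy_j\ne x_ky_k$
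for all $j\in J$, $k\notin J$. Near this point of $\cH$, the subset $J$ singles out groups of
eigenvalues $x_j$, $y_j$, $z_j$ of $X$, $Y$, $XY$. The function
\[
\Theta=\prod_{j\in J}\frac{z_j}{x_jy_j}
\]
is therefore holomorphic there.

\begin{Lem}\label{Lem:second}
We have $\Theta=1+(t-1)^2F$, where $F$ is holomorphic, and on $\cH_1$
\begin{equation}\label{eq:F}
F=\sum_{j\in J,\ k\notin J}\Xi\Big(\frac{x_j}{x_k},\frac{y_j}{y_k}\Big),\qquad
\Xi(x,y)=\frac{xy}{(x-1)(y-1)(xy-1)} .
\end{equation}
\end{Lem}

\begin{proof}
The map $t$ is smooth along $\cH_1$, and $\cH_1$ is irreducible \cite{Na}. So it is enough to
work near a point where the $x_j$ are distinct, and likewise the $y_j$ and the $x_jy_j$. Make
$X$ diagonal and normalize $u_j=1$. The rank one relation gives the Ruijsenaars--Schneider Lax
matrix
\[
Y_{jk}=\frac{(1-t)x_k}{x_j-tx_k}\,Y_{kk}.
\]
Second order perturbation theory gives, modulo $(t-1)^3$,
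\[
\frac{y_j}{Y_{jj}}=1-(t-1)^2\sum_{k\ne j}\frac{x_jx_k}{(x_j-x_k)^2}\,\frac{y_k}{y_j-y_k}.
\]
The same formula holds for $z_j/(x_jY_{jj})$, with $z$ in place of $y$ on the right. Dividing,
we get $z_j/(x_jy_j)=1+(t-1)^2\sum_{k\ne j}\Xi(x_j/x_k,y_j/y_k)$. The terms with $j,k\in J$
cancel, because $\Xi(x^{-1},y^{-1})=-\Xi(x,y)$.
\end{proof}

We use Laurent's theorem \cite{La}: an irreducible subvariety of an algebraic torus in which
torsion points are Zariski dense is a coset of a subtorus. Results of this kind also underlie
\cite{DM,LT}.

\begin{Prop}\label{Prop:roots}
The points of $\cX\setminus\bigcup_m\mathcal Z_m$ with finite orbit lie over finitely many
values of $t$.
\end{Prop}

\begin{proof}
By Theorem \ref{Th:irr}, these points lie over roots of unity. Suppose that their Zariski
closure has a component $\mathcal Z$ on which $t$ is nonconstant. A subgroup of finite index
preserves $\mathcal Z$. If $\mathcal Z$ were a curve, this subgroup would act on it through a
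finite group, since it preserves $t$. Then $\mathcal Z$ would be one of the $\mathcal Z_m$,
which is impossible. So $\dim\mathcal Z\ge2$.

Pass to an irreducible finite cover $\widetilde{\mathcal Z}$ on which the eigenvalues
$x_j,y_j,z_j$ of $X,Y,XY$ are regular functions. Together with $t$, they define a finite map to
$(\C^\times)^{3n+1}$, by Corollary \ref{Cor:finite}. By Proposition \ref{Prop:dehn} and Laurent's
theorem, its image $\mathcal T$ is a coset of a subtorus. In particular, $t$ takes the value
$1$ on $\widetilde{\mathcal Z}$.

Let $\widetilde W$ be a component of the fibre $t=1$. It maps onto a component of the same
fibre of $\mathcal T$. By Lemma \ref{Lem:dich}(2), we can renumber the eigenvalues so that on
$\widetilde W$ the character is the sum of the rank one characters $(x_j,y_j)$, and
$z_j=x_jy_j$. The image $W$ of $\widetilde W$ in $((\C^\times)^2)^n$ is a coset of positive
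dimension. It is a component of the preimage of $\mathcal Z\cap\cX_1$, so a subgroup of finite
index preserves it. Its tangent space is thus a rational $SL_2$-submodule of $\C^n\otimes\C^2$.
Consequently $W$ contains a family
\begin{equation}\label{eq:family}
(x_j,y_j)=(x_j^0\lambda^{k_j},\ y_j^0\mu^{k_j}),\qquad \lambda,\mu\in\C^\times,
\end{equation}
where the integers $k_j$ have sum zero and are not all zero. Let $J$ be the set of indices with
maximal $k_j$. It is a proper subset, and it is separated for general $(\lambda,\mu)$.

The monomial $\Theta$ equals $1$ on the chosen component of $\{t=1\}$ in $\mathcal T$. Hence
$\Theta=t^r$ near that component, for a constant $r$. Take a point of $\widetilde W$ over a
general member of \eqref{eq:family}, and a formal arc in $\widetilde{\mathcal Z}$ through it on
which $t$ is nonconstant. This arc is an integral formal family, so it lifts to $\cH$. Along
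it, Lemma \ref{Lem:second} gives $t^r=1+(t-1)^2F$. Therefore $r=0$ and $F=0$. So \eqref{eq:F}
vanishes identically on the family \eqref{eq:family}.

Now choose $(\lambda_0,\mu_0)$ at which some point with index in $J$ meets some point with
index outside $J$. Put $(\lambda,\mu)=(\lambda_0e^s,\mu_0e^s)$. As $s\to0$, each colliding pair
$(j,i)$, with $j\in J$ and $i\notin J$, contributes $\frac12(k_j-k_i)^{-3}s^{-3}+O(s^{-2})$ to
\eqref{eq:F}. All other pairs contribute $O(s^{-1})$. The leading coefficients are positive, so
\eqref{eq:F} has a pole. This is a contradiction.
\end{proof}

\begin{Thm}[Classification of finite orbits]\label{Th:main}
For every $n\ge2$ there is a finite set $\cE_n$ of roots of unity with the following property.
If $t=\ee(\nu)\notin\cE_n$, then
\[
m\longmapsto\rho_m(\nu)
\]
is an $SL_2(\Z)$-equivariant bijection from $\cS_n$ onto the set of points of $\cX_t$ with
finite orbit.
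\end{Thm}

\begin{proof}
Let $\cE_n$ consist of the values of $t$ in Proposition \ref{Prop:roots}, together with the
values $\ee(\nu)$ for which $\rho_m(\nu)=\rho_{m'}(\nu)$ for some $m\ne m'$. By Theorem
\ref{Th:irr}, they are all roots of unity. There are finitely many of the second kind, because
the traces are Laurent polynomials in $\ee(\nu/M)$. The claim now follows from Theorem
\ref{Th:exist} and Proposition \ref{Prop:curves}.
\end{proof}

In particular, for $t\notin\cE_n$ the stabilizer of every point with finite orbit is a
congruence subgroup. The set $\cS_2$ is a single orbit of six points, which gives the dihedral
representations. The set $\cS_3$ has thirty points, two of which are fixed. Type II first occurs
in ranks $15$ and $21$.

\subsection{Algebraic solutions}
Call a solution of \eqref{eq:CM} \emph{algebraic} if the points $q_j(\tau)$ sweep out an
algebraic curve in the universal elliptic curve.

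\begin{Cor}[Algebraic solutions of the Calogero--Moser system]\label{Cor:alg}
Let $\nu\notin\Q$. A solution of \eqref{eq:CM} with $\sum q_j=0$ is algebraic if and only if
$q_j=b_j-a_j\tau$, where the points $(a_j,b_j)\in\T$ form a translate of
\[
G\qquad\text{or}\qquad\{p\in\T:\ 2p\in G\}\setminus G
\]
for some finite subgroup $G\subset\T$.
\end{Cor}

\begin{proof}
These sets are exactly the supports of the standard configurations with $m\le1$. They give
solutions by Lemma \ref{Lem:locus}, and torsion sections are algebraic.

Conversely, an algebraic solution has finitely many branches over the modular curve. By
(a)--(c), its monodromy has finite orbit, so it equals some $\rho_m(\nu)$. For each $\tau$, the
two connections \eqref{eq:lax} have the same irreducible monodromy and the same nonresonant
exponents. Their underlying bundles on $E_\tau$ are therefore isomorphic. The bundle with
multiplier $\ee(-Q)$ is a sum of line bundles only if $Q$ is semisimple \cite{At}. Since
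$N_{m(p)}\ne0$ when $m(p)\ge2$, we get $m\le1$. Comparing the line bundles identifies the $q_j$
with the $q_p$ modulo the lattice.
\end{proof}

\begin{Rem}\label{Rem:genus}
A standard argument excludes higher genus. Consider a representation of a once-punctured
surface of genus $g\ge2$ with boundary monodromy $\diag(t,\dots,t,t^{1-n})$, where $t$ is not a
root of unity. It is irreducible, as in Lemma \ref{Lem:dich}(3). Suppose that it has finite
orbit. Its stabilizer in the mapping class group of the bordered surface acts projectively and
preserves the two eigenspaces $V_1,V_2$ of the boundary monodromy, where $\dim V_2=1$. The
character $\det_{V_1}\cdot\det_{V_2}^{1-n}$ takes the value $t^{\pm n(n-1)}$ on the boundary
twist. But this twist is the fibre class of the unit tangent bundle of the closed surface,
whose Euler number is nonzero. It therefore has finite order in the abelianization of every
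subgroup of finite index that contains it, which is a contradiction.
\end{Rem}

\end{document}
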